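\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The Connectivity that Forces Linkages and Rooted Subdivisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\e}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
Let $f(k)$ be the least connectivity which guarantees that any $k$ disjoint pairs of vertices in a graph can be joined by disjoint paths. An example of J\o rgensen shows that $f(k)\geq 3k-2$, and Thomas and Wollan proved that $f(k)\leq 10k$. We prove that $f(k)=3k-2$ for all sufficiently large $k$. This is also the exact connectivity which forces a subdivision, with prescribed corner vertices, of every graph with $k$ edges and no isolated vertices.

We show further that only very small graphs need this much connectivity. For an absolute constant $c>0$, connectivity $(3-c)k$ suffices in graphs with at least $4k$ vertices, and $4k$ cannot be lowered. Connectivity $(2+\e)k$ suffices in graphs with at least $C(\e)k$ vertices.
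\end{abstract}

\section{Introduction}
A subdivision of a graph $H$ is obtained by replacing its edges with internally disjoint paths. The vertices of $H$ are called the corner vertices of the subdivision. Mader~\cite{Mad67} proved that a large average degree forces a $K_t$-subdivision, and the correct order $t^2$ was found by two different methods. Koml\'os and Szemer\'edi~\cite{KS} used sublinear expansion, which Shapira and Sudakov~\cite{SS} and Montgomery~\cite{Mon} later developed to find minors and subdivisions on very few vertices. Bollob\'as and Thomason~\cite{BT96,BT98} used linkages, which in a highly connected graph allow the corner vertices to be prescribed. Here we use expansion to solve the basic extremal problem for linkages when the number of paths is large.

A graph with at least $2k$ vertices is \emph{$k$-linked} if, for any distinct vertices $s_1,t_1,\ldots,s_k,t_k$, it has disjoint paths joining $s_i$ to $t_i$, $1\leq i\leq k$. Let
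\[
f(k)=\min\{\kappa:\text{every $\kappa$-connected graph is $k$-linked}\}.
\]
Jung~\cite{Jung} and Larman and Mani~\cite{LM} deduced from Mader's theorem that $f(k)$ is finite. Robertson and Seymour~\cite{RS} showed that $f(k)=O(k\sqrt{\log k})$, and Bollob\'as and Thomason~\cite{BT96} gave the first linear bound, $f(k)\leq 22k$. This was lowered to $12k$ by Kawarabayashi, Kostochka and Yu~\cite{KKY} and to $10k$ by Thomas and Wollan~\cite{TW}.

Thomassen~\cite{Tho} had conjectured that $f(k)\leq 2k+2$. J\o rgensen (see~\cite{FKMPW}) refuted this by noting that $K_{3k-1}$, with $k$ disjoint edges removed, is $(3k-3)$-connected but not $k$-linked. We prove that his example is optimal.

\begin{theorem}\label{exact}
For sufficiently large $k$, every $(3k-2)$-connected graph is $k$-linked. That is, $f(k)=3k-2$.
\end{theorem}

In terms of subdivisions this gives the following, which is tight when $H$ is a matching.

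\begin{corollary}\label{rooted}
Let $k$ be sufficiently large, and let $H$ be a graph with $k$ edges and no isolated vertices. If $G$ is $(3k-2)$-connected, then every injection $V(H)\to V(G)$ gives the corner vertices of some $H$-subdivision in $G$.
\end{corollary}

Theorem~\ref{exact} will follow from a stronger result, which shows that the threshold falls by a linear amount as soon as the graph has $4k$ vertices.

\begin{theorem}\label{stable}
For each $\e>0$ there is some $c>0$ such that, for sufficiently large $k$, every $(2+\e)k$-connected graph with at least $4k$ vertices and minimum degree at least $(3-c)k$ is $k$-linked.
\end{theorem}

The number $4k$ is best possible. Take $k$ pairs of vertices, with all edges between different pairs, and a disjoint clique of order $2k-1$. For each pair, split the clique at random into sets of sizes $k-1$ and $k$, and join one set to each member of the pair. Each pair needs two vertices of the clique, so this graph is not $k$-linked. Two non-empty disjoint sets with no edges between them have at most $k+1$ vertices each, and with high probability the smaller always has $O(\log k)$ vertices. The connectivity is therefore $3k-O(\log k)$.

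The main step towards Theorem~\ref{stable} is to show that no degree condition is needed in somewhat larger graphs.

\begin{theorem}\label{large}
For each $\e>0$ there is some $C$ such that, for sufficiently large $k$, every $(2+\e)k$-connected graph with at least $Ck$ vertices is $k$-linked.
\end{theorem}

As $k$-linked graphs are $(2k-1)$-connected, the constant $2$ is optimal. The closest earlier result is due to Fr\"ohlich, Kawarabayashi, M\"uller, Pott and Wollan~\cite{FKMPW}. They proved that a $(2k+3)$-connected graph is $k$-linked if its order is sufficiently large in terms of $k$ and its tree-width, and they report that Norin and Thomas have indicated a proof without the dependence on tree-width. Theorem~\ref{large} asks for slightly more connectivity, but only for linearly many vertices.

To prove Theorem~\ref{large} we first use sublinear expansion to find, in a supposed counterexample, a set of $O(k)$ vertices with a relatively small neighbourhood. There we set aside a reserve which can join any small proportion of the pairs. We then delete edges until those outside a regular partition almost form a forest. Colouring the trees of this forest at random splits the graph into parts with essentially no loss of total connectivity, and in each part Menger's theorem deals with almost all of the pairs assigned to it.

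Graphs with $O(k)$ vertices are handled by joining one pair at a time, so that each path costs each remaining vertex at most three neighbours. Unless the graph resembles one of the two examples above, the first paths can be made cheaper than this.

Section~\ref{sectools} contains notation and the results we quote. We find the set with a small neighbourhood in Section~\ref{secsmall}, construct the reserve in Section~\ref{secres}, and prove Theorem~\ref{large} in Section~\ref{seclarge}. Section~\ref{secdense} treats graphs with $O(k)$ vertices, Section~\ref{secproofs} completes the remaining proofs, and Section~\ref{secrem} lists some open problems. We omit rounding symbols where they do not affect the argument.

\section{Notation and Tools}\label{sectools}

\subsection{Basic Notation}
For a vertex set $Y$, we write $N(Y)$ for the set of vertices outside $Y$ with a neighbour in $Y$, and let $N[Y]=Y\cup N(Y)$. A subscript indicates the graph when this is not $G$. In a digraph, $N^-(Y)$ is the set of vertices outside $Y$ which send an arc into $Y$. We will use the standard facts that $|N(\cdot)|$ and $|N^-(\cdot)|$ are submodular and that
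\begin{equation}\label{posi}
|N(Y\setminus N[Y'])|+|N(Y'\setminus N[Y])|\leq |N(Y)|+|N(Y')|.
\end{equation}
A \emph{separation} is a partition $(Y,Q,W)$ of the vertex set with no edges between $Y$ and $W$.

A \emph{fan} from a set $A$ to a vertex $u\notin A$ is a collection of paths from $A$ to $u$ which are disjoint except at $u$. By Menger's theorem, the largest size of such a fan is the minimum of $|N(Y)|$, or of $|N^-(Y)|$ in a digraph, over the sets $Y$ which contain $u$ and avoid $A$.

A \emph{pairing} is a vertex set $T$ partitioned into pairs. Its vertices are \emph{terminals}, and a \emph{linkage} for $T$ is a collection of disjoint paths joining its pairs.

We write $a\ll b$ to mean that $a>0$ is sufficiently small in terms of $b$. The integer $k$ is always sufficiently large in terms of all the constants in use, and asymptotic notation treats these constants as fixed.

\subsection{Known Results}
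Call a minor $H$ \emph{dense} if $e(H)\geq 15k|H|$. The second part of the next theorem follows at once from Lemmas 1 and 2 of~\cite{BT96}.

\begin{theorem}[Bollob\'as and Thomason~\cite{BT96}]\label{BT}
Every $22j$-connected graph is $j$-linked. Every $2k$-connected graph with a dense minor is $k$-linked.
\end{theorem}

Mader~\cite{Mad72a} proved that average degree $4j$ forces a $j$-connected subgraph, so average degree $88j$ forces a $j$-linked subgraph. Norin, Postle and Song~\cite{NPS} proved that a graph with average degree $\Omega(k)$ and no dense minor has a subgraph with $O(k)$ vertices and average degree $\Omega(k)$. Together these give the following.

\begin{theorem}\label{NPS}
For each $\alpha>0$ there is an integer $q$ such that, for sufficiently large $k$, every graph with average degree at least $\alpha k$ and no dense minor has a $(2k/q)$-linked subgraph with at most $qk$ vertices.
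\end{theorem}

Kawarabayashi, Kostochka and Yu~\cite{KKY} proved, for $k\geq 2$, that a graph with $n$ vertices is $k$-linked if $3k\leq n\leq 4k-2$ and its minimum degree is at least $(n+5k-5)/3$, or if $n\geq 4k-1$ and its minimum degree is at least $(n+2k-3)/2$. We need only this consequence.

\begin{theorem}\label{KKY}
For $k\geq 2$, every graph with at most $4k-1$ vertices and minimum degree at least $3k-2$ is $k$-linked.
\end{theorem}

We also use the separator theorem of Alon, Seymour and Thomas~\cite{AST}: a graph with $n$ vertices and no $K_t$-minor has a separation $(Y,Q,W)$ with $|Y|,|W|\leq 2n/3$ and $|Q|\leq t^{3/2}n^{1/2}$. Finally, the degree form of Szemer\'edi's Regularity Lemma (see~\cite{KSim}) gives the following.

\begin{lemma}\label{reg}
For each $\xi>0$, every graph with sufficiently large order $n$ has a set of edges, called \emph{regular}, and $O_\xi(1)$ disjoint vertex sets, called \emph{clusters}, with the following properties.
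\begin{itemize}
\item The clusters cover all but at most $\xi n$ vertices, and each vertex in a cluster meets at most $4\xi n$ edges which are not regular.
\item Each regular edge joins two different clusters. If one joins $V$ and $V'$, then there is a regular edge between any subsets of $V$ and $V'$ with more than $\xi|V|$ and $\xi|V'|$ vertices respectively.
\end{itemize}
\end{lemma}

\section{Sets with a small neighbourhood}\label{secsmall}
Throughout Sections~\ref{secsmall}, \ref{secres} and \ref{seclarge} we fix $0<\e\leq 1/2$, a $(2+\e)k$-connected graph $G$, and a pairing $T$ with $k$ pairs which has no linkage. By Theorem~\ref{BT}, $G$ has no dense minor.

We first show that a small set cannot contain most of the neighbours of very many vertices.

\begin{lemma}\label{unbal}
There is a constant $M=M(\e)\geq 1$ such that, for every $A\subset V(G)$, at most $M|A|$ vertices have at least $(2+\e/2)k$ neighbours in $A$. In particular, all but at most $M|A|$ vertices have at least $\e k/2$ neighbours outside $A$.
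\end{lemma}
\begin{proof}
Let $1/M\ll\lambda\ll\beta\ll\e$. Suppose that the set $Z$ of such vertices outside $A$ has size greater than $(M-1)|A|$.

Let $\Gamma$ be the empty graph on $A$. While there is an unused $z\in Z$ and some $a\in N(z)\cap A$ such that joining $a$ to the rest of $N(z)\cap A$ adds at least $\beta k$ edges to $\Gamma$, add these edges by contracting $za$. As $\Gamma$ is a minor of $G$, this stops within $15|A|/\beta$ steps, and we can then order $A$ so that the set $A_a$ of later $\Gamma$-neighbours of each vertex $a$ has size at most $30k$. If $z$ is unused and $a$ is among the first $\beta k$ vertices of $N(z)\cap A$, then $z$ has at least $(2+\e/2-2\beta)k$ neighbours in $A_a$. By averaging, there are sets $A'=A_a$ and $Z'\subset Z$, with $|Z'|\geq\beta Mk/2$, such that every vertex of $Z'$ has this many neighbours in $A'$.

For non-empty $Y\subset Z'$, let $p_a(Y)=|N(a)\cap Y|/|Y|$ and $h(Y)=\sum_{a\in A'}p_a(Y)^2\leq 30k$. Choose $Y$ to maximise $h(Y)+\lambda k\log|Y|$, so that $|Y|\geq e^{-30/\lambda}|Z'|\geq k/\beta^3$. Let $A^*=\{a\in A':p_a(Y)\geq\beta\}$. Given $a\in A^*$, put $p=p_a(Y)$ and $Y_1=Y\cap N(a)$. By the choice of $Y$,
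\[
p\sum_{b\in A'}(p_b(Y_1)-p_b(Y))^2\leq p\,h(Y_1)+(1-p)h(Y\setminus Y_1)-h(Y)\leq\lambda k\log 2,
\]
where the term with $1-p$ is omitted if $p=1$. So $p_b(Y_1)\geq\beta/2$ for all but $4\lambda k/\beta^3\leq\beta k$ vertices $b\in A^*$. Thus each $a\in A^*$ has at least $10k$ common neighbours in $Y$ with all but $\beta k$ vertices of $A^*$. The vertices of $Y$ have on average at least $(2+\e/2-32\beta)k$ neighbours in $A^*$, and at most $30k$ each. Hence at least $\e|Y|/200\geq 10k$ of them have at least $(2+\e/4)k$ neighbours in $A^*$.

Take $2k$ disjoint paths from $T$ to $A^*$ with minimum total length, and let $A_0$ be the set of their ends, paired as in $T$. A vertex of $Y$ on these paths with a neighbour in $A^*\setminus A_0$ must be the penultimate vertex of its path, so there are at most $2k$ such vertices. Join as many pairs of $A_0$ as possible by paths of length two through distinct unused vertices of $Y$, and suppose that $j$ pairs remain. Some unused vertex of $Y$ has at least $(2+\e/4)k$ neighbours in $A^*$, and at most $2k-j$ of these are in $A_0$. Therefore $|A^*\setminus A_0|\geq j+\e k/4$. We can now give each remaining pair its own vertex $b\in A^*\setminus A_0$ which has $10k$ common neighbours in $Y$ with each member of the pair, and greedily join the pair by a path of length four through $b$. This gives a linkage for $T$, a contradiction.
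\end{proof}

In the next lemma we take a minimal set satisfying an inequality with a slowly varying coefficient, which forces expansion as in~\cite{KS,SS,Mon}. If the set is large, the expansion gives a dense minor. For related constructions of minors, see~\cite{KrS}.

\begin{lemma}\label{folner}
For each $0<\rho\leq 1$ there is some $C$ such that, if $|G|\geq Ck$, then there is a non-empty set $X\subset V(G)\setminus T$ with $|X|\leq Ck$ and $|N(X)|\leq\rho|X|$.
\end{lemma}
\begin{proof}
Let $g(x)=\frac{\rho}{2}(1+1/\log(x/k))$ for $x\geq ek$, and $g(x)=\rho$ otherwise. Let $X$ be a minimal non-empty subset of $V(G)\setminus T$ with $|N(X)|\leq g(|X|)|X|$, noting that $V(G)\setminus T$ is such a set. Put $m=|X|$, and suppose that $m>Ck$. Then $\ell=\log(m/k)$ is large in terms of $\rho$ and $\e$. Let $\lambda=\ell^{-3}$, $S=N(X)$ and $J=G[X\cup S]$.

Let $(Y,Q,W)$ be a separation of $J$ with $Y,W\neq\emptyset$, and suppose that $y=|Y\cap X|\leq w=|W\cap X|$. Both $Y\cap X$ and $W\cap X$ are proper subsets of $X$, so
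\[
g(y)y\leq|Q|+|S\cap Y|,\qquad g(w)w\leq|Q|+|S\cap W|,\qquad |S|\leq g(m)(y+w)+|Q|.
\]
The last two inequalities give $|Y|\leq 2y+2|Q|$, and all three give $(g(y)-g(m))y\leq 3|Q|$. As $g(y)-g(m)\geq g(m/2)-g(m)\geq\rho/3\ell^2$, we get $|Q|\geq 2\lambda|Y|$. It follows that every $Y\subset V(J)$ satisfies
\begin{equation}\label{expand}
|N_J(Y)|\geq\lambda\min\{|Y|,|J|-|Y|\}.
\end{equation}
As $J$ has no $K_{31k}$-minor, the separator theorem now shows that $m\leq k^4$.

Let $\beta=1/20M$. We claim that, if $|W_0|\leq m/\ell^4$, then some ball of radius $\ell^5$ in $J-W_0$ contains all but at most $\beta m$ vertices of $J$. Let $Y$ be a maximal, possibly empty, subset of $V(J)\setminus W_0$ with $|Y|\leq|J|/2$ and $|N_J(Y)\setminus W_0|\leq\lambda|Y|/2$. By (\ref{expand}), $|Y|\leq 2m/\ell$, so $W_1=W_0\cup N_J[Y]$ has size at most $3m/\ell$. By maximality, each set $Y'$ of at most $m/3$ vertices in $J-W_1$ has $|N_{J-W_1}(Y')|\geq\lambda|Y'|/2$. By Lemma~\ref{unbal}, some $x\in X\setminus W_1$ has $\e k/2$ neighbours outside $W_1$. The ball around $x$ therefore reaches size $m/3$ within $O(\ell^4)$ steps. After this, by (\ref{expand}), each step in $J-W_0$ adds at least $\lambda\beta m/2$ vertices until at most $\beta m$ remain. This proves the claim.

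Let $h=120k$ and $\nu=\ell^{-10}$, so that $h\nu\geq 1$. We will construct $2h$ disjoint connected sets in turn. Each time, we apply the claim to the union of the previous sets to get a ball $B$, select some vertices of $B$, and join them to its centre by shortest paths in $B$.

With each of the first $h$ sets $P_i$ we record a set $N_i\subset V(J)$ of $\nu m$ vertices which have a neighbour in $P_i$. Call a vertex \emph{full} if it lies in at least $4Mh\nu$ of the previous sets $N_j$. At most $m/4M$ vertices are full. So, while $|N_i|<\nu m$, Lemma~\ref{unbal} gives a vertex of $B\cap X$ with $\e k/2$ neighbours which are neither full nor in $N_i$. Select it and add these neighbours to $N_i$, stopping when $|N_i|=\nu m$. The sets $P_i$ use $O(h\ell^5\nu m/k)=O(m/\ell^5)$ vertices in total, and no vertex lies in more than $5Mh\nu$ of the sets $N_i$.

For each of the last $h$ sets, we have $\sum_i|N_i\setminus B|\leq 5Mh\nu\beta m=h\nu m/4$. So $|N_i\cap B|\geq\nu m/2\geq\nu|B|/4$ for at least $h/2$ values of $i$. By a random choice, some $4/\nu$ vertices of $B$ meet at least $h/4$ of the sets $N_i$, and we select these vertices. These $h$ sets use $O(k\ell^{15})$ vertices in total. As $m=ke^\ell$, the claim applies throughout.

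Contracting the $2h$ sets gives a minor with at least $h^2/4=15k\cdot 2h$ edges, a contradiction.
\end{proof}

\section{The reserve}\label{secres}
We now set aside a random set $R$, which will join the pairs left over at the end. Connectivity under random vertex sampling was studied in~\cite{CGGHK}. As we have no upper bound on $|G|$, we sample only near a set given by Lemma~\ref{folner}.

\begin{lemma}\label{reserve}
There is some $\gamma=\gamma(\e)>0$ such that for each $\rho>0$ the following holds for some $C$. If $|G|\geq Ck$, then there are sets $X,R\subset V(G)\setminus T$ with the properties below, where $U$ consists of $X$ and all vertices with at least $\e k$ neighbours in $X$.
\begin{itemize}
\item[(R1)] $0<|X|\leq Ck$, $|N(X)|\leq\rho|X|$ and $|X\cap R|\leq|X|/2$.
\item[(R2)] Each vertex of $X$ has at least $(2+0.9\e)k$ neighbours outside $R$.
\item[(R3)] Each $Y\subset V(G)\setminus(T\cup R)$ which meets $N[X]$ has $|N(Y)\setminus R|\geq 2k$.
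\item[(R4)] Each pairing in $U\setminus R$ with at most $\gamma k$ pairs has a linkage whose interior vertices lie in $R$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\gamma\ll\theta\ll\e$, where $r=1/\theta$ is an integer. We may assume that $\rho\ll\theta/M$. Take $\rho_0\ll\rho$, and let $X_0$ be given by Lemma~\ref{folner} for $\rho_0$.

Let $S'$ be a maximal subset of $N(X_0)$ with $|N(S')\cap X_0|\leq r|S'|$, and call the other vertices of $N(X_0)$ \emph{hubs}. By Hall's theorem, we can give each hub $r$ neighbours in $X_0$, its \emph{children}, with no vertex a child of two hubs. The set $X_0'=X_0\setminus N(S')$ has $|N(X_0')|\leq(r+1)\rho_0|X_0|$ and $|X_0'|\geq|X_0|/2$. We may therefore take a minimal non-empty set $X\subset X_0'$ with
\begin{equation}\label{mader}
|X|\geq\frac{6}{\e\rho}\left(|N(X)\setminus T|-\frac{\e k}{2}\right).
\end{equation}
If $|N(X)|\geq(2+\e)k$, then (\ref{mader}) gives $|N(X)|\leq\rho|X|$. Otherwise $N[X]=V(G)$, and the same bound holds as $|G|\geq Ck$. Every vertex of $N[X]$ is a hub or lies in $X_0$.

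Let $J$ be the graph on $N[X]\setminus T$ formed by the edges of $G-T$ which meet $X$. No set $Q$ of at most $\e k/5$ vertices separates two vertices of $X$ in $J$. Indeed, $X\setminus Q$ would split into non-empty sets $Y$ and $W$ with $|N(Y)\setminus T|+|N(W)\setminus T|\leq|N(X)\setminus T|+2|Q|$, and one of these would satisfy (\ref{mader}).

Put each vertex of $J$ into $R$ independently with probability $\theta$. With high probability, $|R\cap X|=(\theta+o(1))|X|$ and the following hold.
\begin{itemize}
\item Each vertex of $X_0$ has at least $(2+0.9\e)k$ neighbours outside $R$.
\item Each vertex of $X$ has at least $\theta\e k/2$ neighbours in $R$.
\item Each vertex with at least $\e k/2$ neighbours in $X$ has at least $\theta\e k/4$ neighbours in $R\cap X$.
\end{itemize}
This gives (R1) and (R2).

For the other properties we need to describe separations economically. Call $L\subset X_0$ \emph{simple} if it is the set of vertices of $X_0$ with a neighbour in $F$, for some $F\subset N[X_0]$ with $|F|\leq\log^2k$. There are $e^{o(k)}$ simple sets. Suppose that $X'\subset X_0$, that $Y$ and $W$ are disjoint sets joined by no edge which meets $X'$, and that each vertex of $X'$ has $\Omega(k)$ neighbours in $Y\cup W$. A random set of $\log^2k$ vertices from $(Y\cup W)\cap N[X_0]$ is likely to contain a neighbour of every vertex of $X'$. Taking $F$ to be its intersection with $Y$, we get a simple set $L$ with
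\begin{equation}\label{simple}
Y\cap X'\subset L\quad\text{and}\quad W\cap X'\cap L=\emptyset.
\end{equation}

We now prove (R3). Before sampling $R$, fix $(2+\e)k$ internally disjoint paths in $G$ from $y$ to $t$, for each non-adjacent $y\in V(J)$ and $t\in T$. Given also a simple set $L$, label $y$ \emph{left} and $t$ \emph{right}. Label each other vertex of $X_0$ left if it is in $L$, and each other hub left if at least half of its children are in $L$. Label the remaining hubs and vertices of $X_0$ right. On each of the paths, choose a subpath from a left vertex to a right vertex with no labelled interior vertex, and hence with no interior vertex in $R$. Let $P$ be the set of ends of these subpaths, other than $y$ and $t$, so that $|P|\leq 6k$. By Chernoff's inequality, with high probability, for all choices of $y$, $t$ and $L$, the set $R$ contains at most $7\theta k$ vertices of $P$ and at most $7\theta rk=7k$ children of hubs in $P$.

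Suppose $Y$ violates (R3). Then $G-R$ has a separation $(Y,Q,W)$ with $|Q|<2k$, and we can pick $y\in Y\cap V(J)$ and $t\in W\cap T$. Take $L$ satisfying (\ref{simple}) with $X'=X_0$. Call a vertex of $P$ \emph{misplaced} if it is left and in $W$, or right and in $Y$. By (\ref{simple}), a misplaced vertex is a hub with at least $r/2$ children in $Q\cup R$, so at most $18\theta k$ vertices are misplaced. Each chosen subpath with no end misplaced or in $R$ meets $Q$. Thus $|Q|\geq(2+\e-25\theta)k$, a contradiction.

For (R4), fix $\e k/5$ internally disjoint paths in $J$ between each two non-adjacent vertices $x,x'\in X$. Let $L$ be simple, with $x\in L$ and $x'\notin L$. As $V(J)\setminus X$ is independent in $J$, each of the paths has a subpath from $X\cap L$ to $X\setminus L$ with at most three vertices. With high probability, for all choices of $x$, $x'$ and $L$, at least $\theta^3\e k/10\geq 2\gamma k$ of these subpaths lie in $R\cup\{x,x'\}$. Suppose $J[R\cup\{x,x'\}]$ has a separation $(Y,Q,W)$ with $x\in Y$, $x'\in W$ and $|Q|<2\gamma k$. For $L$ satisfying (\ref{simple}) with $X'=X$, all these subpaths meet $Q$, which is impossible.

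Each vertex of $U\setminus X$ has more than $2\gamma k$ neighbours in $R\cap X$. So, for every $u\in U$ and $x'\in R\cap X$, no set of fewer than $2\gamma k$ other vertices separates $u$ from $x'$ in $G[R\cup\{u\}]$. By Lemma~\ref{unbal}, all but $M\rho|X|$ vertices of $X$ have $\e k/2$ neighbours in $X$. Hence $G[R\cap X]$ has average degree at least $\theta\e k/8$, and contains a $\gamma k$-linked subgraph $H$. Given a pairing $A\subset U\setminus R$ with at most $\gamma k$ pairs, Menger's theorem gives $|A|$ disjoint paths from $A$ to $V(H)$ in $G[R\cup A]$, and we join their ends in $H$.
\end{proof}

\section{Proof of Theorem~\ref{large}}\label{seclarge}

\subsection{Constants}
Take $M$ and $\gamma$ from Lemmas~\ref{unbal} and~\ref{reserve}, and choose
\[
\xi\ll 1/C\ll\rho\ll 1/\Lambda\ll\mu\ll 1/q\leq\delta\ll\gamma,\e,1/M,
\]
where $q$ is given by Theorem~\ref{NPS} for $\alpha=\delta^3$. Suppose that $|G|\geq Ck$, and let $X$, $R$ and $U$ be given by Lemma~\ref{reserve}. We will find a linkage for $T$, and this contradiction will prove Theorem~\ref{large}.

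Apply Lemma~\ref{reg} to $G[U\setminus R]$. Call every edge of $G$ which is not regular \emph{sparse}. Let $X_1$ be the set of vertices of $X\setminus R$ which meet at least $(2+3\e/4)k$ regular edges. At most $\e k|N(X)|$ edges join $X$ to vertices outside $U$, so at most $10\rho|X|$ vertices of $X$ meet $\e k/10$ of these edges. By (R1) and (R2), therefore,
\begin{equation}\label{Xone}
|X_1|\geq|X|/3\quad\text{and}\quad|N(X_1)\setminus R|\leq 12\rho|X|.
\end{equation}

\subsection{Deleting sparse edges}
Form a digraph by replacing each edge of $G-R$ with two opposite arcs. By (R3),
\begin{equation}\label{star}
|N^-(Y)|\geq 2k\quad\text{whenever $Y\subset V(G)\setminus(T\cup R)$ meets $N[X]$.}
\end{equation}
Delete sparse arcs with their head in $X_1$, one at a time, for as long as this preserves (\ref{star}). Let $D$ be the resulting digraph, to which $N^-$ refers from now on. The next lemma is a rooted relative of Mader's theorem~\cite{Mad72b} on cycles in minimally connected graphs.

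\begin{lemma}\label{indeg}
Each vertex of $X_1$ is the head of at most one sparse arc of $D$.
\end{lemma}
\begin{proof}
Suppose $a_1x$ and $a_2x$ are two such arcs. As $a_ix$ cannot be deleted, some set $Y_i$ has equality in (\ref{star}), where $a_i\notin Y_i$ and $x$ is the only out-neighbour of $a_i$ in $Y_i$. By submodularity, $Y=Y_1\cap Y_2$ also has $|N^-(Y)|=2k$. Since $x$ meets more than $2k$ regular edges, it has a neighbour in $Y$, so $Y\setminus\{x\}$ meets $N[X]$. But removing $x$ from $Y$ removes $a_1$ and $a_2$ from $N^-(Y)$ and adds at most $x$, contradicting (\ref{star}).
\end{proof}

\subsection{Moving the terminals}
The fans given by (\ref{star}) may use the rest of the graph in quite different ways for different vertices of $X_1$. We now find a subset which the terminals need enter only once.

\begin{lemma}\label{lean}
There is a non-empty set $Z\subset X_1$ such that $S=N^-(Z)$ has size at most $\mu|Z|$ and the following holds. Let $J$ be any graph on $Z\cup S$ containing the underlying edge of each arc of $D$ with its head in $Z$, and let $A\subset S$ have size $2k$. Then, for all but at most $\mu|Z|$ vertices $u\in Z$, there is a fan of size $(2-\delta)k$ from $A$ to $u$ in $J$.
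\end{lemma}
\begin{proof}
Define the increasing function
\[
\phi(s)=\Lambda^{\min\{s,5\}}+\Lambda^6\max\{s-5,0\}.
\]
By (\ref{Xone}), there is a minimal non-empty set $Z\subset X_1$ with $|Z|\geq k\phi(|N^-(Z)|/k)$. Let $s=|S|/k\geq 2$ and $\sigma=\Lambda^{\min\{s-\delta,5\}}\geq 1$. If $s\leq 5+\delta/2$ then $\sigma s\leq 6\Lambda^{-\delta/2}\phi(s)$, and otherwise $\sigma s\leq 12\phi(s)/\delta\Lambda$. In either case,
\begin{equation}\label{sigma}
7\sigma sk/\delta\leq\mu|Z|,
\end{equation}
and in particular $|S|\leq\mu|Z|$.

Let $B$ be the set of vertices $u\in Z$ without the required fan. For $u\in B$, consider the sets $Y\subset V(J)\setminus A$ containing $u$ which minimise $|N_J(Y)|$, and let $Y_u$ be a minimal one. Write $Q=N_J(Y_u)$ and $W=V(J)\setminus N_J[Y_u]$, so that $|Q|<(2-\delta)k$. Let $s_1=|N^-(Y_u\cap Z)|/k$ and $s_2=|N^-(W\cap Z)|/k$. We have $N^-(Y_u\cap Z)\subset Q\cup(S\cap Y_u)$, and similarly for $W$. Using $A\cap Y_u=\emptyset$ and (\ref{star}), we get
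\[
s_1\leq s-\delta,\qquad s_1+s_2\leq s+4,\qquad|S\cap Y_u|\geq\delta k.
\]
Both $Y_u\cap Z$ and $W\cap Z$ are proper subsets of $Z$. If $s_1>5$, the minimality of $Z$ would give
\[
|Z|/k\leq\phi(s_1)+\phi(s_2)+2\leq 2\Lambda^5+2+\Lambda^6(s-5-\delta)<\phi(s).
\]
So $s_1\leq 5$, and hence $|Y_u\cap Z|\leq k\phi(s_1)\leq\sigma k$.

Each set $N_J[Y_u]$ thus contains at most $3\sigma k$ vertices of $B$. By Tur\'an's theorem there is a set $B'\subset B$, with $|B'|\geq|B|/7\sigma k$, such that $v\notin N_J[Y_u]$ for all distinct $u,v\in B'$. For such $u$ and $v$, (\ref{posi}) and the choice of $Y_u$ and $Y_v$ give $Y_u=Y_u\setminus N_J[Y_v]$. The sets $Y_u$, $u\in B'$, are therefore disjoint. Each contains $\delta k$ vertices of $S$, so $|B'|\leq s/\delta$, and (\ref{sigma}) gives $|B|\leq\mu|Z|$.
\end{proof}

Fix such sets $Z$ and $S$, noting that $|Z|\geq 2k/\mu$. Let $J$ be the graph on $Z\cup S$ consisting of all regular edges within this set and the underlying edges of all arcs of $D$ with their head in $Z$. By (\ref{star}), $D$ has a fan of size $2k$ from $T$ to a vertex of $Z$. Stop each of its paths at its first vertex in $J$. The ends form a pairing $A\subset S$, and it suffices to find a linkage for $A$ in $G[V(J)\cup R]$.

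Let $Z'$ be the set of vertices of $Z$ which have a fan as in Lemma~\ref{lean} and have at most $300Mk$ neighbours in $Z$. As $e(G[Z])\leq 15k|Z|$, we have $|V(J)\setminus Z'|\leq|Z|/5M$. Every vertex of $Z$ has at least $(2+3\e/4)k$ neighbours in $V(J)$. By Lemma~\ref{unbal}, at least $|Z|/2$ vertices of $Z'$ have at least $\e k/4$ neighbours in $Z'$.

Each $a\in A\setminus U$ meets no regular edge, and so sends a sparse arc of $D$ to some vertex $a^+\in Z$. By Lemma~\ref{indeg}, these vertices $a^+$ are distinct.

\subsection{Splitting the graph}
By Lemma~\ref{indeg}, the sparse edges of $J$ can be assigned injectively to their ends in $Z$. So each component of the graph they form on $V(J)$ is either a tree with one vertex in $S$, or avoids $S$ and has at most one cycle. Add an auxiliary edge between the members of each pair of $A$. In the resulting graph $F$, every component still has at most one cycle.

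As $|J|=O(k)$, we can delete a set $E$ of $o(k)$ vertices from $F$ so that the remaining components have at most $k^{1/3}$ vertices. To do this, break the cycle in each larger component, and then repeatedly delete the root of a minimal rooted subtree which is too large. For each pair of $A$, consider its two terminals $a$ together with the vertices $a^+$, where defined. Whenever one of these vertices is in $E$, add all of them to $E$. We still have $|E|=o(k)$.

Colour the components of $F-E$ independently, using colour $0$ with probability $\delta$ and each of the colours $1,\ldots,q$ with probability $p=(1-\delta)/q$. Let $V_i$ be the set of vertices with colour $i$, and let $A_i=A\cap V_i$. Each $A_i$ is a union of pairs, and $a^+$ has the same colour as $a$.

Given any family of disjoint sets, each inside a component of $F-E$, Hoeffding's inequality shows that the number with colour $i$ is within $k^{3/4}$ of its expectation with probability $1-\exp(-\Omega(k^{1/6}))$. We may therefore assume that this holds for any $O(k)$ families fixed in advance. In particular, $|A_0|\leq 2\delta k+o(k)$ and $|A_i|\leq 2pk+o(k)$ for $i\geq 1$, and $G[Z'\cap V_0]$ has at least $\delta^2\e k|Z|/20$ edges.

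\begin{lemma}\label{split}
With high probability the following holds for all $u\in Z'\cap V_0$ and $1\leq i\leq q$. There is a fan of size $(2-2\delta)pk$ from $A_i$ to $u$ in $J[V_i\cup\{u\}]$.
\end{lemma}
\begin{proof}
For each $u\in Z'$, fix $(2-\delta)k-o(k)$ disjoint paths in $J-E$ from $A$ to $N_J(u)$. Deleting the regular edges splits each path into \emph{segments}, each inside a component of $F-E$.

Let $\mathcal Y$ and $\mathcal W$ be sets of clusters with no regular edge from a member of $\mathcal Y$ to a member of $\mathcal W$. On each path, select the first segment which ends in $N_J(u)$ or in a cluster outside $\mathcal W$. This segment starts in $A$ or in a cluster outside $\mathcal Y$, as any previous segment ends in a member of $\mathcal W$. There are $O(k)$ choices for $u$, $\mathcal Y$, $\mathcal W$ and $i$. With high probability, for all of them, at least $(2-\delta)pk-o(k)$ selected segments have colour $i$.

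Suppose the fan does not exist. Then $J[V_i]$ has a separation $(Y,Q,W)$ with $|Q|<(2-2\delta)pk$, $A\cap Y=\emptyset$ and $N_J(u)\cap W=\emptyset$. Let $\mathcal Y$ be the set of clusters with more than a proportion $\xi$ of their vertices in $Y$, and define $\mathcal W$ similarly. By Lemma~\ref{reg}, there is no regular edge between their members. A selected segment inside $Y$ starts in a cluster outside $\mathcal Y$, so there are at most $\xi|U|$ of these. Similarly, at most $\xi|U|$ lie inside $W$. All other selected segments with colour $i$ meet $Q$, so $|Q|\geq(2-\delta)pk-2\xi|U|-o(k)$. As $|U|\leq 2Ck$, this is a contradiction.
\end{proof}

\subsection{Joining the pairs}
Fix a colouring with all these properties. As $G[Z']$ has maximum degree at most $300Mk$, deleting any $\delta^3|Z|$ vertices from $G[Z'\cap V_0]$ leaves average degree at least $\delta^3k$. Since $(q^2+2)k\leq\delta^3|Z|$, Theorem~\ref{NPS} gives disjoint $(2k/q)$-linked subgraphs $H_1,\ldots,H_q$ of $G[Z'\cap V_0]$ which avoid all the vertices $a^+$.

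Let $1\leq i\leq q$. Any set of fewer than $(2-2\delta)pk$ vertices misses a vertex of $H_i$. By Lemma~\ref{split} and Menger's theorem, $J[V_i\cup V(H_i)]$ therefore has $(2-2\delta)pk$ disjoint paths from $A_i$ to $V(H_i)$, meeting these sets only at their ends. Choose them with as few edges as possible which are not of the form $aa^+$. If $a\in A_i\setminus U$ starts none of the paths, then $a^+$ lies on none of them, for otherwise we could restart that path at $a$.

For each pair of $A_i$ in which both terminals start a path, join the ends of the two paths in $H_i$. Discard the other paths. Over all $i$, and counting the pairs in $A_0$ and $E$, at most $5\delta k\leq\gamma k$ pairs of $A$ remain unjoined.

Let $a\notin U$ be a terminal in one of these pairs. If $a$ started a discarded path, move it to the second vertex of that path, which lies in $Z$ and has the same colour as $a$. Otherwise, move it to $a^+$. The remaining terminals are now at distinct unused vertices of $U\setminus R$, so (R4) joins them through $R$. This completes the linkage, and the proof of Theorem~\ref{large}.\qed

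\section{Graphs with few vertices}\label{secdense}
We now drop the assumptions made at the start of Section~\ref{secsmall}, and consider graphs with $O(k)$ vertices.

\subsection{Joining one pair at a time}
A vertex has at most three neighbours on a shortest path, which suggests an induction with minimum degree $3k$. To preserve connectivity as well, we move the terminals across small separations, as in~\cite{RS,TW}.

\begin{lemma}\label{greedy}
Let $\alpha,C>0$ and let $k$ be sufficiently large. Let $G$ be a $2k$-connected graph with at most $Ck$ vertices, and let $T$ be a pairing with $k$ pairs. If each vertex outside $T$ has degree at least $(3+\alpha)k$, then $T$ has a linkage.
\end{lemma}
\begin{proof}
Suppose not, and let $\lambda=\alpha/2C$. Consider subgraphs $H\subset G$ with a pairing $T'$, of $j\leq k$ pairs, which has no linkage in $H$, such that $X=V(H)\setminus T'$ is non-empty and
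\begin{itemize}
\item[(a)] $d_H(x)\geq 3j+\alpha k/2+\lambda|X|$ for each $x\in X$, and
\item[(b)] $|N_H(Y)|\geq 2j$ for each non-empty $Y\subset X$.
\end{itemize}
The pair $(G,T)$ is an example. Choose one with $|X|$ as small as possible.

We first show that
\begin{equation}\label{slack}
|N_H(Y)|>2j+\lambda|X\setminus Y|\quad\text{whenever }\emptyset\neq Y\subsetneq X.
\end{equation}
Otherwise let $Y$ be a minimal set for which this fails. By (b), there are $2j$ disjoint paths from $T'$ to $N_H(Y)$ which meet $N_H[Y]$ only at their ends. These ends form a pairing $T''$ with no linkage in $H'=H[Y\cup T'']$. In passing to $H'$ we delete $|N_H(Y)|-2j\leq\lambda|X\setminus Y|$ vertices of $N_H(Y)$, so (a) holds. By minimality, $|N_H(Y')|\geq|N_H(Y)|$ for all non-empty $Y'\subset Y$, so (b) holds. This contradicts the choice of $H$.

Each vertex of $X$ has at least $j+\alpha k/2$ neighbours in $X$, so (\ref{slack}) shows that $H[X]$ is $(\lambda\alpha k/2)$-connected. If $j\leq\lambda\alpha k/50$, then $H[X]$ is $j$-linked, while (b) and Hall's theorem give a matching of $T'$ into $X$. This would give a linkage, so $j>\lambda\alpha k/50$. Thus $\ell=3+|X|/j$ is bounded by a constant.

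Call a path $P$ \emph{admissible} if it joins a pair of $T'$, has at most $\ell$ vertices and its interior in $X$, and $|N_{H-P}(Y)|\geq 2j-2$ for each non-empty $Y\subset X\setminus V(P)$. For any path $P$ with at most $\ell$ vertices, (\ref{slack}) shows that
\begin{equation}\label{nearly}
\emptyset\neq Y\subset X\setminus V(P)\text{ and }|N_{H-P}(Y)|\leq 2j-2\quad\text{imply}\quad|X\setminus Y|\leq\ell/\lambda.
\end{equation}

We claim that an admissible path exists. Call a terminal \emph{weak} if it has at most $\sqrt k$ neighbours in $X$. Some $v\in X$ is adjacent to at most $2\sqrt k$ weak terminals. Delete the edges from $v$ to these terminals to get $H'$. Then $d_{H'}(v)\geq 2j$. If $\{v\}\subsetneq Y\subset X$, then (\ref{slack}) gives $|N_{H'}(Y)|\geq|N_H(Y\setminus\{v\})|-1\geq 2j$. So $H'$ has a fan of size $2j$ from $T'$ to $v$. For some pair, the two paths of the fan form a path $P$ with at most $\ell$ vertices. On each of the other $2j-2$ paths, the vertex before $v$ has more than $\sqrt k$ neighbours in $X$. For any set $Y$ as in (\ref{nearly}), this vertex lies in $N_H[Y]$, so the path meets $N_{H-P}(Y)$. Hence $P$ is admissible.

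Now let $P$ be a shortest admissible path. Call a non-empty set $Y\subset X\setminus V(P)$ \emph{tight} if $|N_{H-P}(Y)|=2j-2$. The set $X\setminus V(P)$ is tight. By (\ref{nearly}) any two tight sets intersect, so by submodularity some tight set $Y^*$ is contained in all the others.

Suppose $u\in Y^*$ has at least four neighbours on $P$. A shortcut through $u$ gives a shorter path $P'$, which cannot be admissible. So some non-empty $Y'\subset X\setminus V(P')$ has $|N_{H-P'}(Y')|\leq 2j-3$. By (\ref{nearly}), $Y=Y'\setminus V(P)$ is non-empty, and $N_{H-P}(Y)\subset N_{H-P'}(Y')\cup\{u\}$. Thus $Y$ is a tight set not containing $u$, a contradiction.

Each vertex of $Y^*$ therefore has at most three neighbours on $P$. Use $P$ to join its pair, and move the other terminals to $N_{H-P}(Y^*)$ along disjoint paths in $H-P$, as before. The subgraph induced on $N_{H-P}[Y^*]$ satisfies (a) and (b) with $j-1$ pairs, and has no linkage. If $Y^*\neq X$, this contradicts the choice of $H$. If $Y^*=X$, we have another example with the same $|X|$ and fewer pairs, and we repeat the argument. As $j$ cannot fall to $\lambda\alpha k/50$, we reach a contradiction.
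\end{proof}

\subsection{Cheap paths}
Call a pairing $T$ with $k$ pairs \emph{$\eta$-extremal} in $G$ if $G-T$ has at most $(2+\eta)k$ vertices and at most $\eta k^2$ non-adjacent pairs of vertices. Outside this case, the next lemma will create the surplus degree needed in Lemma~\ref{greedy}. For a weight function $w$, we write $w(Y)$ for the total weight of the vertices of $Y$.

\begin{lemma}\label{cheap}
Let $\alpha\ll\eta\ll\e,1/C$, with $\e\leq 1/2$. Let $G$ be a $(2+\e)k$-connected graph with at most $Ck$ vertices and minimum degree at least $(3-\alpha)k$, and let $T$ be a pairing with $k$ pairs which is not $\eta$-extremal. If $w:V(G)\to[0,5/4]$ has $w(G)\leq(3+\alpha)k$, then some pair is joined by a path $P$ which avoids the other terminals and has $w(P)\leq 3-\alpha$.
\end{lemma}
\begin{proof}
Suppose not. Let $X=V(G)\setminus T$ and $\omega=\min_{x\in X}w(x)$. Given $v\in X$ and $B\subset X\setminus\{v\}$ with $|B|\leq\e k$, take a fan of size $2k$ from $T$ to $v$ in $G-B$ in which each path contains exactly one neighbour of $v$. The set $W\subset X$ of vertices not on the fan contains $B$, and contains at least $(1-\alpha)k$ neighbours of $v$. The fan gives a path through $v$ for each pair, so
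\begin{equation}\label{fan}
(3-\alpha)k\leq w(G)-w(W)+kw(v),\quad\text{and hence}\quad w(W)\leq kw(v)+2\alpha k.
\end{equation}

First take $w(v)=\omega$, and let $B$ consist of the $\e k$ heaviest vertices of $X\setminus\{v\}$. Then (\ref{fan}) gives $\sum_{x\in B}(w(x)-\omega)\leq 4\alpha k$, so $\sum_{x\in X}(w(x)-\omega)\leq\sqrt\alpha k$. As $w(T)\leq 5k/2$, the first inequality in (\ref{fan}) now gives $\omega\geq 1/4C$. Call $x\in X$ \emph{light} if $w(x)\leq\omega+\alpha^{1/4}$. All but $\alpha^{1/4}k$ vertices of $X$ are light.

If a light vertex $v$ had a set $B$ of $\eta^2k$ non-neighbours in $X\setminus\{v\}$, then we would have $w(W)\geq(1-\alpha+\eta^2)k\omega$, contradicting (\ref{fan}). So $X$ has at most $C(\eta^2+\alpha^{1/4})k^2\leq\eta k^2$ non-adjacent pairs, and hence $|X|>(2+\eta)k$.

Each terminal has at least $(1-\alpha)k$ neighbours in $X$, so each pair is joined by a path whose interior consists of two light vertices. The average weight of these paths is at most
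\[
\frac{w(T)}{k}+2\omega+2\alpha^{1/4}\leq 3+\alpha-\eta\omega+2\alpha^{1/4}<3-\alpha,
\]
a contradiction.
\end{proof}

\subsection{The extremal case}
This is the only place where we need $G$ to have at least $4k$ vertices.

\begin{lemma}\label{extremal}
Let $\eta\ll\e$. Let $G$ be a $(2+\e)k$-connected graph with at least $4k$ vertices and minimum degree at least $(3-\eta)k$. Then every $\eta$-extremal pairing $T$ with $k$ pairs has a linkage.
\end{lemma}
\begin{proof}
Let $\eta\ll\beta\ll\e$. At most $\beta k/10$ vertices of $G-T$ have more than $\beta k$ non-neighbours in $G-T$. Each of these has at least $(1+\beta/2)k$ neighbours in $T$, and so is adjacent to both members of at least $\beta k/2$ pairs. Use each such vertex to join a different pair, and delete these paths. Let $T'$ be the remaining pairing. As $|G|\geq 4k$, at least $|T'|$ other vertices remain. Keep a set $X$ of exactly $|T'|$ of them. The graph $G'=G[T'\cup X]$ is $(2+\e/2)k$-connected and has minimum degree at least $(3-\beta)k$.

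By Menger's theorem, there is a bijection $\phi:T'\to X$ with each terminal $a$ adjacent to $\phi(a)$. Write $a'$ for the partner of $a$, and call their pair \emph{bad} if $\phi(a)$ and $\phi(a')$ are not adjacent. Choose $\phi$ with as few bad pairs as possible. If there are none we are done, so suppose $s$ lies in a bad pair.

For distinct terminals $a$ and $b$, write $a\to b$ if $\phi(b)$ is adjacent to both $a$ and $\phi(a')$. This digraph has no arcs between partners, and all its in-degrees and out-degrees are at least $(1-3\beta)k$. Given a directed cycle of length two or three, we can \emph{rotate} it by giving each of its terminals the image of the next. Afterwards none of these terminals is in a bad pair, and the other pairs are unchanged. So $s$ lies in no such cycle.

Let $O$ and $I$ be the sets of out-neighbours and in-neighbours of $s$. They are disjoint, with no arc from $O$ to $I$, and they cover all but $6\beta k$ terminals. Each terminal in $O$ therefore sends arcs to all but $12\beta k$ terminals of $O$, and each terminal in $I$ receives arcs from all but $12\beta k$ terminals of $I$. Call a terminal \emph{flexible} if it lies in $O$ or $I$ and forms a 2-cycle with at least $k/2$ members of the same set. By counting, all but $200\beta k$ terminals are flexible.

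Let $O'$ be the set of terminals in $O$ with a flexible partner. At most $(2+206\beta)k$ vertices of $G'$ lie outside $O'\cup\phi(I)$. By connectivity, there are $a\in O'$ and $b\in I$ with $a$ adjacent to $\phi(b)$. Choose $d\notin\{b,b'\}$, in the same set $O$ or $I$ as $a'$, so that $d$ forms a 2-cycle with $a'$ and $\phi(d)$ is adjacent to $\phi(b)$. Rotate this 2-cycle, which creates no bad pair and does not involve $s$, $s'$ or $a$. For the new bijection we have $s\to a\to b\to s$ if $b\neq a'$, and $s\to a\to d\to s$ if $b=a'$. Rotating this cycle reduces the number of bad pairs, a contradiction.
\end{proof}

\section{Proofs of Theorems~\ref{exact} and~\ref{stable}}\label{secproofs}

\begin{proof}[Proof of Theorem~\ref{stable}]
Assume $\e\leq 1/2$, take $C$ from Theorem~\ref{large}, and let $c\ll\tau\ll\alpha\ll\eta\ll\e,1/C$. Let $G$ be as in the theorem, and let $T$ be a pairing with $k$ pairs. By Theorem~\ref{large} and Lemma~\ref{extremal}, we may assume that $|G|\leq Ck$ and that $T$ is not $2\eta$-extremal. Let $L$ be the set of vertices outside $T$ with degree at most $(3+\alpha/4)k$. By Lemma~\ref{greedy}, we may assume that $L\neq\emptyset$.

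We will join $r=\tau^2k$ pairs in turn by paths with at most $3/\tau$ vertices, deleting each path as we go. At each step at most $3\tau k$ vertices have been deleted, so Lemma~\ref{cheap} applies to the remaining graph and pairing, with $\e/2$ and $2C$ in place of $\e$ and $C$.

We choose the paths by the method of multiplicative weights. For $x\in L$, let $n(x)$ be the number of its neighbours deleted so far, and let $\Phi=\sum_{x\in L}\exp(n(x)/\sqrt k)$ and $\pi(x)=\exp(n(x)/\sqrt k)/\Phi$. Give each remaining vertex $v$ the weight
\[
w(v)=\tau+\sum_{x\in L\cap N_G(v)}\pi(x).
\]
The total weight is at most $(C\tau+3+\alpha/4)k\leq(3+\alpha)(k-r)$. Lemma~\ref{cheap} gives a path $P$ with at most $3/\tau$ vertices and $\sum_{x\in L}\pi(x)|N_G(x)\cap V(P)|\leq 3-\alpha$. Deleting $P$ multiplies $\Phi$ by at most $\exp((3-\alpha+o(1))/\sqrt k)$.

After $r$ steps, each $x\in L$ therefore has
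\[
n(x)\leq(3-\alpha+o(1))r+\sqrt k\log|L|\leq(3-\alpha/2)r.
\]
Every remaining vertex outside $T$, whether or not it is in $L$, now has degree at least $3(k-r)+\alpha r/4$. The remaining graph is $2k$-connected, so Lemma~\ref{greedy} joins the other $k-r$ pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
Let $G$ be $(3k-2)$-connected. If $|G|\leq 4k-1$, apply Theorem~\ref{KKY}. Otherwise, apply Theorem~\ref{stable} with $\e=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rooted}]
Replace the image of each $v\in V(H)$ by a clique of $d_H(v)$ copies of it, each with the same neighbours. This does not decrease the connectivity. Pair the $2k$ copies according to the edges of $H$, and take a linkage by Theorem~\ref{exact}. Identifying the copies again gives the subdivision.
\end{proof}

\section{Final remarks}\label{secrem}
As we use the Regularity Lemma, the value of $k$ from which Theorem~\ref{exact} applies is very large. Some lower bound on $k$ is needed, as planar graphs show that $f(2)\geq 6$. It is natural to ask whether $f(k)\leq 3k$ for every $k$.

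Lemma~\ref{greedy} needs only $2k$-connectivity, but is confined to graphs with $O(k)$ vertices. In larger graphs the extra connectivity $\e k$ is what allows us to set the reserve aside. We have not determined whether every $2k$-connected graph with minimum degree $(3+o(1))k$ is $k$-linked.

Our results concern subdivisions with prescribed corner vertices. When the corners may be chosen freely, the average degree which forces a $K_t$-subdivision is expected to be $(9/64+o(1))t^2$ (see~\cite{MonSurvey}). There the corners have to be chosen together with the paths, and our methods do not settle this problem.

\end{document}
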